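# Power savings for eigenfunctions of randomly perturbed Laplacians on arbitrary closed manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ingremeau and Vogel improved Hörmander's $L^\infty$ bound by a power for a random unitary conjugate of the Laplacian in negative curvature. We improve their exponent and remove the curvature assumption. We then remove the conjugation, obtaining a power saving for all eigenfunctions of the perturbed operator itself. As a consequence, almost every metric in an explicit random conformal family has power savings both in sup norms and in the Weyl law.

## 1. Introduction

### 1.1 Setting

Let $(X,g)$ be a smooth closed Riemannian manifold of dimension $d\ge2$. Fix $0<\beta<1/2$, put $\ell=h^\beta$, and consider
$$H=H_0+\delta\sum_{j}\omega_jQ_j,\qquad H_0=-\tfrac12h^2\Delta_g+V,\qquad p_0=\tfrac12|\xi|^2+V .$$
We treat two models.

* **(P)** $V=0$ and $Q_j=\mathrm{Op}_h(q_j)$ is selfadjoint, with all $q_j$ supported in a fixed compact subset of $T^*X$.
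* **(V)** $Q_j$ is multiplication by a function $q_j\ge0$ on $X$. The real deterministic potential $V$ may depend on $h$, and $\|V\|_{C^k}\le C_kh^{-\rho_0(k-2)_+}$ for all $k$ and some $\rho_0<1/2$.

Let $I$ be a compact interval with $\min I-\max V\ge c_0>0$. We assume the following.

1. The $\omega_j$, at most $h^{-C}$ in number, are i.i.d. and bounded. Their fixed law dominates a positive multiple of Lebesgue measure on some interval.
2. The $q_j$ are real, $\|q_j\|_{C^k}\le C_k\ell^{-k}$, and $\sum_jq_j\ge c_0$ on $p_0^{-1}(I)$. Their supports have diameter at most $C\ell$, and each point lies in at most $C$ of them.
3. For some $\varepsilon_0>0$, $\ \delta\le h^{2\beta+\varepsilon_0}$ and $\delta^2h^{\beta-2}\ge h^{-\varepsilon_0}$.

Model (P) covers the setting of [IV, Hypotheses 2.1, 2.4, 2.6]. For $\delta=h^\alpha$, assumption 3 reads $\beta<\min(\alpha/2,\,2-2\alpha)$, which allows any $\beta<2/5$.

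Write $U(s)=e^{-isH/h}$. *With overwhelming probability* means with probability $1-O(h^\infty)$.

### 1.2 Previous results

An $L^2$-normalized solution of $-\Delta_g\psi=\lambda^2\psi$ satisfies $\|\psi\|_\infty=O(\lambda^{(d-1)/2})$, and the Weyl remainder is $O(\lambda^{d-1})$ (Avakumović, Levitan, Hörmander [H]). Dynamical assumptions give logarithmic gains [B, CG1]. Power savings are known in the presence of special structure, for example in [IS, CL].

For Baire generic metrics, Sogge and Zelditch [SZ] replaced $O$ by $o$. For predominant $C^\nu$ metrics with $\nu$ large, Canzani and Galkowski [CG2] obtained the Weyl remainder $O(\lambda^{d-1}(\log\lambda)^{-1/\Omega})$. They also record the long-standing expectation of a power saving for typical metrics.

Ingremeau and Vogel [IV, Theorem 2.8] treat model (P) in negative curvature. For eigenfunctions $U(t)\phi$ of the *conjugated* operator $U(t)H_0U(-t)$, with $\delta=h^\alpha$, they obtain the bound $h^{-\frac{d-1}2+\Gamma'-\varepsilon}$, where
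$$\Gamma'=\min\Big\{1-\alpha-\frac\beta2,\ \alpha-2\beta,\ \frac{(d-1)\beta}2\Big\}.$$
For operators like $H$ itself, Moy [M] studies spectral statistics near Anosov energy levels, in windows no shorter than a multiple of $h/|\log h|$. To my knowledge, no power saving was known for the eigenfunctions of $H$, or for a dense set of metrics.

### 1.3 New results

No assumption is made on the curvature or on the geodesic flow.

**Theorem 1 (the conjugated operator).** *In model (P), fix $t,\varepsilon>0$. Let $\phi$ be a deterministic unit vector in the range of $\mathbf 1_{[E-Ch,E+Ch]}(H_0)$, with $E\in I$. With overwhelming probability, uniformly in $\phi$,*
$$\|U(t)\phi\|_\infty\le h^{-\frac{d-1}2+\frac{(d-1)\beta}2-\varepsilon}.$$

Thus the first two terms of $\Gamma'$ disappear. The suprema of the gains over $(\alpha,\beta)$ compare as follows.

| | $d=2$ | $d=3$ | general $d$ |
|---|---|---|---|
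| [IV], negative curvature | $1/7$ | $2/9$ | $(d-1)/(2d+3)$ |
| Theorem 1, any manifold | $1/5$ | $2/5$ | $(d-1)/5$ |

By a union bound, the estimate holds simultaneously for all members with energy in $I$ of any eigenbasis chosen in advance. It therefore holds for all eigenfunctions, with an extra factor equal to the square root of the multiplicity. The proof in [IV] also fixes $\phi$ before $\omega$. This is necessary on the sphere, because conjugation preserves multiplicities. The next two theorems have no such restriction.

**Theorem 2 (the perturbed operator itself).** *Consider model (V), or model (P) with $q_j\ge0$. Put*
$$\gamma_*=\tfrac{(d-1)\beta}2\ \text{ in (V)},\qquad \gamma_*=\min\big\{\tfrac{(d-1)\beta}2,\,1-2\beta\big\}\ \text{ in (P)}.$$
*Let $(E_k,\psi_k)$ be an orthonormal eigensystem of $H$, and let $0<\gamma<\gamma_*$ and $\varepsilon>0$. With overwhelming probability,*
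$$\sup_{x\in X,\ E\in I}\ \sum_{|E_k-E|\le h^{1+\gamma}}|\psi_k(x)|^2\le h^{1-d+\gamma-\varepsilon}.$$
*In particular, every normalized eigenfunction of $H$ with eigenvalue in $I$ satisfies $\|\psi\|_\infty\le h^{-\frac{d-1}2+\frac\gamma2-\varepsilon}$.*

The last result concerns a single random metric, independent of the frequency. Let $\{x_{kj}\}_j$ be a maximal $2^{-k}$-separated subset of $X$. Let $\chi_0\ge 0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let the $\omega_{kj}$ be independent and uniform on $[-1,1]$. For $\sigma>2$ and $k_0$ sufficiently large, put
$$g_\omega=Fg,\qquad F=1+\sum_{k\ge k_0}2^{-k\sigma}\sum_j\omega_{kj}\,\chi_0\big(2^k\operatorname{dist}(\cdot,x_{kj})\big).$$
For every $\sigma'<\sigma$, the metric $g_\omega$ is $C^{\sigma'}$ and tends to $g$ in $C^{\sigma'}$ as $k_0\to\infty$.

**Theorem 3 (random metrics).** *Let $0<\gamma<\min\{\frac{d-1}{2\sigma+1},\ \frac\sigma2-1,\ 1\}$.*

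*(a) Almost surely, all solutions of $-\Delta_{g_\omega}\psi=\lambda^2\psi$ with $\lambda\ge1$ satisfy*
$$\|\psi\|_\infty\le C_\omega\lambda^{\frac{d-1-\gamma}2}\|\psi\|_{L^2}.$$

*(b) There is $\sigma_0=\sigma_0(X,g)$ such that, if $\sigma>\sigma_0$, then almost surely*
$$\#\{k:\lambda_k(g_\omega)\le\lambda\}=(2\pi)^{-d}|B^d|\operatorname{vol}(g_\omega)\lambda^d+O_\omega(\lambda^{d-1-\gamma}).$$

*(c) Let $\gamma(\lambda)$ be any function tending to $0$. One can replace $\sigma$ by a sequence $\sigma_k\to\infty$, so that $g_\omega$ is $C^\infty$ and both estimates hold almost surely for large $\lambda$ with $\gamma=\gamma(\lambda)$.*

Hence, for every finite $\nu$, power savings hold on a dense set of $C^\nu$ metrics. Savings beyond every power of $\log\lambda$ hold on a dense set of smooth metrics. Our notion of typicality differs from the predominance of [CG2], and we do not claim that the exponents are optimal.

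### 1.4 Method

Split a wave at $x$ according to its $\ell^{1-d}$ directions of arrival $\nu$. Attach a random coupling constant $\theta_\nu$ to each direction. The Fourier variable dual to $\theta_\nu$ measures the time spent in the corresponding part of the perturbation.

For the wave arriving from direction $\nu$, this time is at least some $c>0$. After total time $T$, the times are essentially nonnegative and sum to $O(T)$. So the Fourier supports in $\theta$ of the different pieces overlap at most $O(T)$ times. Only the last bounded time interval needs a semiclassical approximation, and $T$ can be a power of $1/h$.

That different rays collect independent phases is the idea of [IV]. The directional decomposition is in the spirit of [CG1]. The use of positivity in the coupling constants goes back to Wegner [W], and counting overlaps of Fourier supports is a classical device of Fefferman and Córdoba. Truncating rough coefficients near scale $h^{1/2}$ follows Smith [S].

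We use the standard calculus of the classes $S_\rho$ and $\Psi_\rho$, $\rho<1/2$, in which each derivative costs $h^{-\rho}$ ([Z], [IV, Appendix A]). The quantization $\mathrm{Op}_h$ sends real symbols to selfadjoint operators and functions of $x$ to multiplication operators. We write $\|\cdot\|$ for the $L^2(X)$ norm and $\|Y\|_{2m}=(\mathbb E|Y|^{2m})^{1/2m}$. Constants depend on $V,q_j,\delta$ only through the constants in our assumptions.

## 2. Fourier analysis in the coupling constants

Let $K\subset\mathbb R^N$ be compact and convex. A Banach-valued function on $\mathbb R^N$ has *type $K$* if it extends to an entire function with
$$\|f(\theta)\|\le C\exp\big(\max_{\tau\in K}\tau\cdot\operatorname{Im}\theta\big).$$
Types add under products. By the Paley–Wiener–Schwartz theorem, a scalar function of type $K$ has *spectrum* in $K$: it is the Fourier transform of a distribution supported in $K$.

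**Lemma 4.** *Let $L$ be selfadjoint, and let $A_1(s),\dots,A_N(s)$ be bounded, selfadjoint and norm continuous. Suppose $(\langle A_\nu(s)y,y\rangle)_\nu\in K$ for all $s$ and all unit vectors $y$. Then the forward propagator of $i\partial_sy=(L+\sum\theta_\nu A_\nu(s))y$ over an interval of length $T$ has type $TK$.*

*Proof.* The Dyson series in the interaction picture is entire in $\theta$. Moreover $\partial_s\|y\|^2=2\sum_\nu\operatorname{Im}\theta_\nu\langle A_\nu y,y\rangle$. Apply Gronwall's inequality. ∎

**Lemma 5.** *Let $m\ge1$ be an integer and $T\ge c>0$. Suppose that $|f_\nu|\le B$ on $\mathbb R^N$ and that $f_\nu$ has type*
$$K_\nu=\{\tau:\ \tau_\nu\ge c,\ \ \min_\mu\tau_\mu\ge-c/(4m),\ \ |\tau|_1\le T\},\qquad 1\le \nu\le N.$$
*Let $\theta_1,\dots,\theta_N$ be independent centred Gaussians with standard deviations at least $R$. Then, with $D=4mT/c$,*
$$\mathbb E\Big|\sum_\nu f_\nu\Big|^{2m}\le D^m\,\mathbb E\Big(\sum_\nu|f_\nu|^2\Big)^m+8\sqrt N\,(DN^2B^2)^me^{-c^2R^2/16}.$$

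*Proof.* Let $G$ be the square root of the Gaussian density. Let $G_0$ be its orthogonal projection onto functions with spectrum in $[-c/4,c/4]^N$. Gaussian tail bounds give $\|G-G_0\|_{L^2}^2\le2Ne^{-c^2R^2/8}$.

Put $f=\sum f_\nu$. The $L^2$ function $f_\nu f^{m-1}G_0$ has spectrum in
$$\Omega_\nu=\{\tau+\tau':\ \tau_\nu\ge3c/4,\ |\tau|_1\le mT,\ |\tau'|_\infty\le c/4\}.$$
A point of $\Omega_\nu$ has $\nu$-th coordinate at least $c/2$. It also has at most $D$ coordinates that are at least $c/2$. So no point belongs to more than $D$ of the sets $\Omega_\nu$. Plancherel and Cauchy–Schwarz give
$$\int|f|^{2m}|G_0|^2\le D\int\Big(\sum_\nu|f_\nu|^2\Big)|f|^{2m-2}|G_0|^2 .$$
By Hölder's inequality, $\int|f|^{2m}|G_0|^2\le D^m\int(\sum|f_\nu|^2)^m|G_0|^2$. Finally replace $|G_0|^2$ by $G^2$ on both sides, using $\big\|G^2-|G_0|^2\big\|_{L^1}\le2\|G-G_0\|_{L^2}$. ∎

## 3. Deterministic estimates

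Fix a small $\varepsilon\in(0,\varepsilon_0/4)$ and put
$$\rho=\tfrac12-\varepsilon,\qquad r=h^\rho,\qquad w=h^\varepsilon\ell .$$
We take $\varepsilon$ so small that $\rho\ge\rho_0$ and $r+\delta/\ell\le2h^\varepsilon w$. Note that $h/r^2=h^{2\varepsilon}$. Losses $h^{-C\varepsilon}$ are harmless, since $\varepsilon$ is arbitrary.

Call $L=H_0+\delta B$ *admissible* if $B$ is selfadjoint and

* in model (P), lies in a bounded subset of $\Psi_\beta^{\rm comp}$;
* in model (V), is multiplication by a function in a bounded subset of $S_\beta$.

Both $H_0$ and $H$ are admissible. Ellipticity and Sobolev embedding give
$$\|v\|_\infty+h\|\nabla v\|_\infty\le Ch^{-d/2}\|\langle L\rangle^dv\|.\tag{1}$$

In a chart, $L$ has full symbol $p+hp_1$, where $p=p_0+\delta b$, the function $b$ is a real principal symbol of $B$, and $p_1\in S_\rho^1$. For bounded $\xi$,
$$|\partial^\alpha p|\le C_\alpha r^{-(|\alpha|-2)_+}.\tag{2}$$
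Let $\Phi_L^s$ and $\Phi^s$ be the Hamiltonian flows of $p$ and $p_0$. On compact sets and for bounded $s$, the variational equations and Gronwall's inequality give
$$|\partial^\alpha\Phi_L^s|\le C_\alpha r^{1-|\alpha|}\quad(|\alpha|\ge1),\qquad \operatorname{dist}(\Phi_L^s\zeta,\Phi^s\zeta)\le C\delta/\ell.\tag{3}$$

Near $p_0^{-1}(I)$, base points of trajectories have speed at least $c$ and bounded acceleration. So there is $t_1>0$ such that they move a distance at least $c|s|$ in time $|s|\le t_1$. Consequently, for $\zeta,\zeta'$ in that region and in the same fibre,
$$\operatorname{dist}(\Phi_L^s\zeta,\zeta')\ge c(|s|+|\zeta-\zeta'|),\qquad|s|\le t_1.\tag{4}$$

Say that a vector $y$ with $\|y\|\le h^{-C}$ is *localized at $\zeta$* if $y=Ay+O(h^\infty)$ for some $A\in\Psi_\rho^{\rm comp}$ with full symbol supported in a ball $B(\zeta,Cr)$. An operator in $\Psi_\rho$ whose full symbol vanishes on this ball maps $y$ to $O(h^\infty)$. Vectors localized in disjoint balls are orthogonal modulo $O(h^\infty)$.

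**Lemma 6.** *If $L$ is admissible and $y$ is localized at $\zeta$, then $e^{-isL/h}y$ is localized at $\Phi_L^s\zeta$, uniformly for bounded $s$ and $\zeta$.*

*Proof.* After splitting the time interval into boundedly many pieces, we may work in one chart. For $a\in S_\rho^{\rm comp}$, the composition formula gives
$$\tfrac ih[L,\mathrm{Op}_h(a)]=\mathrm{Op}_h(\{p,a\}+h^{2\varepsilon}a')+O(h^\infty),\qquad a'\in S_\rho,\quad\operatorname{supp}a'\subset\operatorname{supp}a.$$
Indeed, by (2), the terms of order $k\ge2$ have size $h^{k-1}r^{2-2k}=h^{2\varepsilon(k-1)}$, and $p_1$ contributes $O(h/r^2)$.

By (3), composition with $\Phi_L^s$ preserves $S_\rho^{\rm comp}$. Solving the transport equations successively and summing asymptotically gives $A_s\in\Psi_\rho^{\rm comp}$ with $A_0=A$ and $\partial_sA_s+\frac ih[L,A_s]=O(h^\infty)$. Its symbol is supported in $\Phi_L^s(B(\zeta,Cr))\subset B(\Phi_L^s\zeta,C'r)$. Then $e^{-isL/h}A=A_se^{-isL/h}+O(h^\infty)$, which proves the lemma. ∎

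**Wave packets.** Fix $x\in X$ and $E$ with $\operatorname{dist}(E,I)\le w$. All estimates will be uniform in $x$ and $E$. Use normal coordinates at $x$, and a fixed cutoff $\kappa$ equal to $1$ near $0$. Choose $\chi\in C_c^\infty(\mathbb R^d)$ with $\sum_{n\in\mathbb Z^d}\chi(\cdot-n)=1$. Define $u_n$, $\zeta_n$ and $\mathcal N$ by
$$\langle v,u_n\rangle=[\chi(hD/r-n)(\kappa v)](0),\qquad\zeta_n=(x,rn),\qquad\mathcal N=\{n:|p_0(\zeta_n)-E|\le w\}.$$
For $n\in\mathcal N$ we have $\|u_n\|^2\le C(r/h)^d$. The packet $u_n$ is localized at $\zeta_n$, because its frequency width is $r$ and its spatial width is $h/r=h^{2\varepsilon}r$.

Partition $\mathcal N$ into *cells* $\nu$, according to which cube of a grid of side $\ell$ contains $rn$. There are $O(\ell^{1-d})$ cells. Put
$$u_\nu=\sum_{n\in\nu}u_n,\qquad u=\sum_\nu u_\nu,\qquad\mathcal S(v)=\Big(\sum_\nu|\langle v,u_\nu\rangle|^2\Big)^{1/2}.$$
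The cells and the vectors $u_\nu$ do not depend on $\omega$.

**Lemma 7.** *Let $L$ be admissible and $\Lambda=(L-E)/h$. Suppose $\|\langle\Lambda\rangle^kv\|\le C_kh^{-C}$ for all $k$, with $C$ independent of $k$. Then*
$$v(x)=\langle v,u\rangle+O(h^\infty),\qquad\mathcal S(v)\le Ch^{-\varepsilon}(\ell/h)^{\frac{d-1}2}\|\langle\Lambda\rangle v\|+O(h^\infty).$$

*Proof.* If $a\in S^0_\rho$ is supported where $|p-E|\ge r$, then $ra/(p-E)\in S_\rho^{-2}$ by (2). The elliptic parametrix construction, which gains $h/r^2$ at each step, gives
$$\mathrm{Op}_h(a)=r^{-k}A_k(L-E)^k+O(h^\infty)_{\Psi^{-\infty}},\qquad A_k\in\Psi_\rho^{-2k}.$$
Since $h/r\le h^{1/2}$, it follows that $\mathrm{Op}_h(a)v=O(h^\infty)$ in $L^\infty$.

Apply this to $1-\sum_{n\in\mathcal N}\chi(\xi/r-n)$, multiplied by a spatial cutoff to the $r$-ball about $x$. This gives the first claim. In the same way, $\langle v,u_n\rangle=O(h^\infty)$ unless $|p(\zeta_n)-E|\le Cr$.

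Since $\partial_\xi p=\xi+O(\delta/\ell)$ at $x$, one partial derivative of $p(x,\cdot)$ is bounded away from zero on each cube. So each cell contains $O((\ell/r)^{d-1})$ of these remaining $n$, and
$$\mathcal S(v)^2\le C(\ell/r)^{d-1}\sum_{n\in\mathcal N}|\langle v,u_n\rangle|^2+O(h^\infty).\tag{5}$$

For $s,s'\in[0,t_1]$, the Gram kernel $\langle e^{is\Lambda}u_n,e^{is'\Lambda}u_{n'}\rangle$ is $O((r/h)^d)$. By Lemma 6 and (4), it is $O(h^\infty)$ unless $|s-s'|\le Cr$ and $|n-n'|\le C$. Schur's test gives, for all $y\in L^2$,
$$\sum_{n\in\mathcal N}\int_0^{t_1}|\langle e^{-is\Lambda}y,u_n\rangle|^2ds\le Cr(r/h)^d\|y\|^2.$$
Use this with $y=v$ and $y=\Lambda v$, together with $|f(0)|^2\le C\int_0^{t_1}(|f|^2+|f'|^2)$. The sum in (5) is then at most $Cr(r/h)^d\|\langle\Lambda\rangle v\|^2$. Finally, $(\ell/r)^{d-1}r(r/h)^d=h^{-2\varepsilon}(\ell/h)^{d-1}$. ∎

## 4. Square-root cancellation up to polynomial times

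**Proposition 8.** *Fix $t>0$, sufficiently small in model (V). Let $\phi$ be deterministic, with $\|\phi\|\le h^{-C}$. Suppose that either*

* *(i) $v=U(t)\phi$, and put $T=1$; or*
* *(ii) all $q_j\ge0$ and $v=\int_t^Tb(s)U(s)\phi\,ds$, where $b$ is deterministic, $\|b\|_{L^1}\le C$, and $t\le1\le T\le h^{-\gamma}$ for a fixed $\gamma<\gamma_*$.*

*Then, for every integer $m\ge1$,*
$$\|\langle v,u\rangle\|_{2m}\le C_m\sqrt T\,\|\mathcal S(v)\|_{2m}+O(h^\infty).$$

*Proof.* By unitarity, $\langle v,u\rangle$ and $\mathcal S(v)$ are $O(h^{-C})$ for all real values of the $\omega_j$. We may therefore ignore events of probability $O(h^\infty)$, and change the law of $\omega$ by $O(h^\infty)$ in total variation.

**Step 1: assigning sites to cells.** Put $\zeta_n(s)=\Phi^s\zeta_n$ for $-t\le s\le0$. Call $j$ *large* if $\sup|q_j|\ge c_0/(2C)$, where $C$ is the overlap constant. The large $q_j$ sum to at least $c_0/2$ on $p_0^{-1}(I)$. Since $w/\ell\to0$, they sum to at least $c_0/3$ along every ray $\zeta_n(\cdot)$. The support of a large $q_j$ contains a ball of radius $c\ell$, so only $O(1)$ such supports meet any ball of radius $C\ell$.

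Let $J_\nu$ be the set of large $j$ such that $q_j(\zeta_n(s))\ne0$ for some $n\in\nu$ and some $s$. Here $s$ ranges over $[-t,0]$ in model (P), and over $[-t,-t/2]$ in model (V).

The rays of a cell stay within $C\ell$ of each other, and a ray spends time $O(\ell)$ in each support. Hence $\tau_{nj}=\int_{-t}^0q_j(\zeta_n(s))\,ds$ satisfies
$$|J_\nu|\le C/\ell,\qquad|\tau_{nj}|\le C\ell,\qquad\sum_{j\in J_\nu}\tau_{nj}\ge c_0t/6\quad(n\in\nu).\tag{6}$$

We claim that each $J_\nu$ meets only $O(1)$ of the sets $J_\mu$. Choose one point $\zeta_\nu$ from each cell.

In model (P), $J_\mu\cap J_\nu\ne\emptyset$ implies $\operatorname{dist}(\Phi^{s_\mu}\zeta_\mu,\zeta_\nu)\le C\ell$ for some $|s_\mu|\le t$. If two such cells have $|s_\mu-s_{\mu'}|\le t_1$, then $|\zeta_\mu-\zeta_{\mu'}|\le C\ell$ by (4). Covering $[-t,t]$ by intervals of length $t_1$ proves the claim.

In model (V), let $\xi$ range over the sphere $p_0(x,\xi)=E$. Every $\zeta_n$ is within $Cw$ of this sphere. Let $y(s,\xi)$ be the base point of $\Phi^{-s}(x,\xi)$, for $0\le s\le t$. Hamilton's equations and their linearization give
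$$\partial_sy=-\xi+O(s),\qquad\partial_\xi y=-s\,\mathrm{Id}+O(s^2).$$
So $y+s\xi$, as a function of $s\xi$, has Lipschitz constant $O(t)$. For small $t$ and $s,s'\in[t/2,t]$, the inequality $|y(s,\xi)-y(s',\xi')|\le C\ell$ therefore forces $|\xi-\xi'|\le C'\ell$. This proves the claim.

We can now colour the cells with $O(1)$ colours, so that cells of the same colour have disjoint $J_\nu$. It suffices to bound $\sum_\nu\langle v,u_\nu\rangle$ over one colour. Label its cells $1,\dots,N$.

**Step 2: Gaussian coordinates.** The law of $\omega_j$ dominates $c\,dx$ on an interval $A$. Let $Y$ be uniform on the middle third of $A$, and let $Z$ be an independent standard Gaussian. Then $Y+h^\varepsilon Z$ has density at most $3/|A|$, and lies in $A$ with overwhelming probability.

Up to $O(h^\infty)$ in total variation, the law of $\omega_j$ is thus a mixture of this law, with weight $\varpi=c|A|/3$, and a law with bounded support. So we may assume that
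$$\omega_j=\omega_j'+h^\varepsilon e_jZ_j.$$
Here the pairs $(\omega_j',e_j)$ are i.i.d., $\omega_j'$ is bounded, $e_j$ is Bernoulli with mean $\varpi$, and the $Z_j$ are standard Gaussians independent of everything else.

By (6) and Hoeffding's inequality, there is $c>0$ such that, with overwhelming probability,
$$\sum_{j\in J_\nu}e_j\tau_{nj}\ge2c\qquad\text{for all }\nu\text{ and all }n\in\nu.\tag{7}$$
Condition on the pairs $(\omega'_j,e_j)$ and assume (7). Let $J_\nu'=\{j\in J_\nu:e_j=1\}$, and let $\bar Z_\nu$ be the mean of the $Z_j$ over $J_\nu'$.

Condition also on the differences $Z_j-\bar Z_\nu$ for $j\in J_\nu'$, and on all $Z_j$ with $j\notin\bigcup J_\nu'$. These variables are independent of the $\bar Z_\nu$. We obtain
$$H=H'+h\sum_{\nu=1}^N\theta_\nu A_\nu,\qquad A_\nu=\mathrm{Op}_h(a_\nu),\quad a_\nu=\sum_{j\in J_\nu'}q_j,\quad\theta_\nu=\delta h^{\varepsilon-1}\bar Z_\nu,$$
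where $H'$ is now a fixed selfadjoint operator. The $\theta_\nu$ are independent centred Gaussians. By (6) and assumption 3, their standard deviations are at least $c'\delta h^{\varepsilon-1}\ell^{1/2}\ge c'h^{-\varepsilon}$.

**Step 3: the long time interval.** Write $v=U(t)v_0(\theta)$. In case (i), $v_0=\phi$ has type $\{0\}$. In case (ii), $v_0=\int_t^Tb(s)U(s-t)\phi\,ds$.

Bounded overlap gives $\|\sum\pm A_\nu\|\le C$ for every choice of signs. In case (ii) we also have $A_\nu\ge0$ in model (V), and $A_\nu\ge-Ch^{1-2\beta}$ in model (P) by the sharp Gårding inequality. In model (P), $Th^{1-2\beta}\to0$ because $\gamma<\gamma_*$. By Lemma 4, in all cases $v_0$ has type
$$\{\tau:\ \min_\mu\tau_\mu\ge-o(1),\ \ |\tau|_1\le CT\}.\tag{8}$$

**Step 4: the last time interval.** Fix $n\in\nu$. Let $\chi_s\in S_{\beta+\varepsilon}$ be a real cutoff, smooth in $s$, equal to $1$ on $B(\zeta_n(s),w)$ and supported in $B(\zeta_n(s),2w)$. Put
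$$B_\mu(s)=\mathrm{Op}_h\big(\chi_s\,[a_\mu-a_\mu(\zeta_n(s))]\big),\qquad A_\mu^n(s)=a_\mu(\zeta_n(s))+B_\mu(s).$$
The symbol of $\sum\pm B_\mu(s)$ lies in $h^\varepsilon S_{\beta+\varepsilon}$, uniformly in the signs. Hence $\|\sum\pm B_\mu(s)\|\le Ch^\varepsilon$.

Let $W_n(\theta)$ be the propagator from time $-t$ to time $0$ generated by $H'/h+\sum\theta_\mu A_\mu^n(s)$. Factor out the scalar part and apply Lemma 4. This shows that $W_n$ has type
$$\tau^n+\{|\tau|_1\le Ch^\varepsilon\},\qquad\tau_\mu^n=\int_{-t}^0a_\mu(\zeta_n(s))\,ds.\tag{9}$$
We have $|\tau^n|_1\le C$, and $\tau_\nu^n\ge2c$ by (7). For $\mu\ne\nu$, we have $\tau^n_\mu=0$ in model (P), because $J_\mu\cap J_\nu=\emptyset$. In model (V), $\tau^n_\mu\ge0$.

With overwhelming probability, $h^\varepsilon|Z_j|\le1$ for all $j$. On this event $H$ is admissible and $|\theta_\mu|\le h^{-1}$. By Lemma 6, $U(s)u_n$ is localized at $\Phi_H^s\zeta_n$. By (3) and $r+\delta/\ell=o(w)$, its localization ball lies in $B(\zeta_n(s),w)$, where the symbol of $A_\mu-A_\mu^n(s)$ vanishes. Therefore
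$$(A_\mu-A_\mu^n(s))U(s)u_n=O(h^\infty),\qquad-t\le s\le0.$$
Duhamel's formula gives $W_n^*u_n=U(-t)u_n+O(h^\infty)$. On this event, then,
$$\langle v,u_\nu\rangle=f_\nu(\theta)+O(h^\infty),\qquad f_\nu(\theta):=\sum_{n\in\nu}\langle W_n(\theta)v_0(\theta),u_n\rangle .$$

The functions $f_\nu$ are defined for all $\theta$, and are $O(h^{-C})$ on $\mathbb R^N$. By (8) and (9), for small $h$ they satisfy the hypotheses of Lemma 5, with $CT$ in place of $T$. The error term in that lemma is $O(h^\infty)$, because $R\ge c'h^{-\varepsilon}$. Averaging over the conditioning completes the proof. ∎

## 5. Proofs of Theorems 1 and 2

### Proof of Theorem 1

Put $Q=\sum\omega_jQ_j$. The Egorov theorem [IV, Proposition A.3], valid on any closed manifold, states that conjugation by $U(t)$ preserves $\Psi_\beta^{\rm comp}$ when $\delta\le h^{2\beta+\varepsilon_0}$. Its bounds depend only on symbol seminorms, so they are uniform in $\omega$. Hence
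$$L=U(t)H_0U(-t)=H_0+\delta\big(Q-U(t)QU(-t)\big)$$
is admissible.

The vector $v=U(t)\phi$ lies in the range of $\mathbf 1_{[E-Ch,E+Ch]}(L)$. Lemma 7 and Proposition 8(i) give
$$\|v(x)\|_{2m}\le C_mh^{-\varepsilon}(\ell/h)^{(d-1)/2}\qquad\text{for all }m\text{ and }x.$$
By Markov's inequality and a union bound, with overwhelming probability $|v|\le h^{-2\varepsilon}(\ell/h)^{(d-1)/2}$ on an $h^{d+1}$-net of $X$. The gradient bound (1) extends this estimate to $X$. ∎

### Proof of Theorem 2

Put $T=h^{-\gamma}$, and take $\varepsilon$ so small that
$$T^2\ell^{d-1}\le h^{4\varepsilon}.\tag{10}$$
Fix $t\le1/4$ as in Proposition 8. Let $\Lambda=(H-E)/h$, and for a function $G(z)$ define
$$\mu(G)=\mu_{x,E}(G)=h^{d-1}\sum_kG\big((E_k-E)/h\big)|\psi_k(x)|^2 .$$
Lemma 7 and Cauchy–Schwarz over the $O(\ell^{1-d})$ cells give the deterministic bound
$$\mu_{x,E}(\mathbf 1_{[-1,1]})\le Ch^{-2\varepsilon},\qquad\operatorname{dist}(E,I)\le w.\tag{11}$$
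If $G$ decreases rapidly, uniformly in $h$, then by (1) the eigenvalues with $|E_k-E|\ge h^{1/2}$ contribute $O(h^\infty)$ to $\mu(G)$. We discard them below. Note that $h^{1/2}=o(w)$.

**A self-improving inequality.** Let $1\le S\le T$ and $G(z)=\int b(s)e^{-isz}ds$, where $b$ is smooth, supported in $[t,S]$, and $\|b^{(k)}\|_{L^1}\le C_k$ for all $k\ge0$.

Applying Lemma 7 to $G(\Lambda)^*y$ for unit vectors $y$ shows that $\|G(\Lambda)(\delta_x-u)\|=O(h^\infty)$. So $v=G(\Lambda)u$ satisfies
$$\mu(G)=h^{d-1}\langle v,u\rangle+O(h^\infty),\qquad h^{d-1}\|\langle\Lambda\rangle v\|^2=\mu(\langle z\rangle^2|G|^2)+O(h^\infty).$$
Proposition 8(ii) with $\phi=u$, followed by Lemma 7, gives
$$\|\mu(G)\|_{2m}\le C_mh^{-\varepsilon}\Big(S\ell^{d-1}\,\big\|\mu(\langle z\rangle^2|G|^2)\big\|_{2m}\Big)^{1/2}+O(h^\infty).\tag{12}$$

**Iteration.** Put
$$M_k=\sup\big\{\|\mu_{x,E}(\mathbf 1_{[-1/T,1/T]})\|_{2m}:\ x\in X,\ \operatorname{dist}(E,I)\le2^{-k}w\big\}.$$
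Choose $\varphi(z)=\int\hat\varphi(s)e^{-isz}ds\ge\mathbf 1_{[-1,1]}(z)$ with $\hat\varphi\in C_c^\infty(-1,1)$. Choose a real even $\vartheta\in C_c^\infty(-2t,2t)$ equal to $1$ on $[-t,t]$. Splitting the time integral with $\vartheta$ gives
$$\varphi(Tz)=G_0(z)+2\operatorname{Re}G(z),$$
where $G_0=O(T^{-1}\langle z\rangle^{-\infty})$ and $G$ corresponds to
$$b(s)=\mathbf 1_{s>0}\,T^{-1}(1-\vartheta(s))\hat\varphi(s/T).$$
We have $\|b\|_{L^1}\le C$, and $\|b^{(k)}\|_{L^1}\le C_k/T$ for $k\ge1$. Hence $G=O(\langle Tz\rangle^{-1}\langle z\rangle^{-\infty})$.

Let $\operatorname{dist}(E,I)\le2^{-k-1}w$. By (11), $|\mu(G_0)|\le Ch^{-2\varepsilon}/T$. Summing over windows of length $1/T$ gives $\|\mu(\langle z\rangle^2|G|^2)\|_{2m}\le CM_k+O(h^\infty)$. By (12) and (10),
$$M_{k+1}\le Ch^{-2\varepsilon}/T+Ch^\varepsilon(M_k/T)^{1/2}\le C'h^{-2\varepsilon}/T+h^{2\varepsilon}M_k .$$
Since $M_0\le Ch^{-2\varepsilon}$, a fixed number $k\ge\gamma/(2\varepsilon)$ of steps yields
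$$M_k\le C_mh^{-2\varepsilon}/T.\tag{13}$$

Apply Markov's inequality and a union bound, with $E$ in an $h/T$-net of $I$ and $x$ in a polynomially fine net of $X$. By (1), the sums being estimated are Lipschitz in $x$ with constant $O(h^{-C})$. Every window in the theorem is covered by $O(1)$ windows centred on the net. This proves Theorem 2. ∎

### A pointwise Weyl law

Define the smoothed step function
$$\Theta(z)=\frac1{2\pi}\int_z^\infty\!\!\int\vartheta(s)e^{isz'}\,ds\,dz'.$$
Under the hypotheses of Theorem 2, we claim that for $x\in X$ and $E\in I$,
$$\big\|\mu_{x,E}(\mathbf 1_{(-\infty,0]}-\Theta)\big\|_{2m}\le C_mh^{\gamma-2\varepsilon}.\tag{14}$$

Indeed, $\Theta(2z)-\Theta(z)=2\operatorname{Re}G(z)$, where $G$ corresponds to a fixed smooth $b$ supported in $[t,4t]$. For $1\le S\le T$, estimate (13) gives
$$\|\mu(\langle z\rangle^2|G(Sz)|^2)\|_{2m}\le Ch^{-2\varepsilon}/S.$$
By (12) and (10), it follows that $\|\mu(G(S\,\cdot))\|_{2m}\le Ch^{-2\varepsilon}\ell^{(d-1)/2}\le C/T$.

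Sum this over the $O(\log T)$ dyadic values of $S$. What remains is $\mathbf 1_{z\le0}-\Theta(S'z)$ for some $S'\in(T,2T]$. This function is $O(\langle Tz\rangle^{-\infty})$, so (13) bounds its contribution. This proves (14).

## 6. Proof of Theorem 3

Take $k_0$ so large that the terms of the series for $F-1$ have absolute values summing to at most $1/2$. Choose $\gamma'>\gamma$ in the permitted range. Then choose $\beta$ and $\rho_0$ with
$$\beta<\frac2{2\sigma+1},\qquad\frac{(d-1)\beta}2>\gamma',\qquad\beta<\rho_0<\frac12,\qquad\sigma\rho_0>1+\gamma'.$$

**Reduction to model (V).** Put $a=F^{(d-2)/4}$ and $W=\Delta_ga/a$. The function $W$ is bounded, because $F$ is bounded in $C^2$. For $v=a\psi$, integration by parts gives
$$\int\big(|\nabla\psi|_{g_\omega}^2-\lambda^2|\psi|^2\big)\,d\mathrm{vol}_{g_\omega}=\int\big(|\nabla v|_g^2+(W-\lambda^2F)|v|^2\big)\,d\mathrm{vol}_g.\tag{15}$$

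For a large integer $n$, let $h=n^{-1/2}$. Let $F_h$ be $F$ with only the levels $2^k\le h^{-\rho_0}$ retained, so that $\|F-F_h\|_\infty\le Ch^{1+\gamma'}$. Put $H=-\frac12h^2\Delta_g-\frac12F_h$. For all $\lambda^2\in[n,n+1)$,
$$\tfrac12h^2(-\Delta_g+W-\lambda^2F)=H-R,\qquad\|R\|_\infty\le Ch^{1+\gamma'},\tag{16}$$
where $R$ is a real function.

Select the level $k$ with $2^{-k}\le h^\beta<2^{1-k}$, and condition on all other levels. Then $H$ belongs to model (V), with $\delta=2^{-k\sigma-1}$ and $I=[-\frac18,\frac18]$. Assumption 3 follows from $\sigma>2$ and $(2\sigma+1)\beta<2$. The bounds on $V$ follow from
$$\sum_{2^k\le h^{-\rho_0}}2^{k(i-\sigma)}\le C_ih^{-\rho_0(i-2)_+}.$$
All constants are uniform in the conditioning.

Apply Theorem 2 and (14) with exponent $\gamma'$, integrating (14) over $x$. With probability $1-O(n^{-\infty})$,
$$\sup_{x,\ E\in I}\sum_{|E_k-E|\le h^{1+\gamma'}}|\psi_k(x)|^2\le h^{1-d+\gamma},\qquad\big|\#\{k:E_k\le0\}-\operatorname{Tr}\Theta(H/h)\big|\le h^{1-d+\gamma}.\tag{17}$$
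By Borel–Cantelli, almost surely (17) holds for all large $n$.

**Proof of (a).** Let $\psi$ be an eigenfunction with $\lambda^2\in[n,n+1)$. By (15) and (16), $v=a\psi$ solves $Hv=Rv$. It is bounded, by elliptic regularity.

The potential of $H+1$ is at least $1/4$. By the maximum principle, $K=(H+1)^{-1}$ has norm at most $4$ on $L^\infty$. Iterating $v=Kv+KRv$ gives $v=K^dv+\sum_{i=1}^dK^iRv$. So $\|v\|_\infty\le2\|K^dv\|_\infty$ for small $h$. By Cauchy–Schwarz,
$$|K^dv(x)|^2\le\big\|\langle H/h^{1+\gamma'}\rangle v\big\|^2\sum_k\frac{|\psi_k(x)|^2}{(E_k+1)^{2d}\,\langle E_k/h^{1+\gamma'}\rangle^2}.$$
The first factor is at most $C\|v\|^2$. In the sum, the eigenvalues in $I$ contribute $O(h^{1-d+\gamma})$ by (17). The others contribute $O(h^{2+2\gamma'-d})$ by (1). This proves (a).

**Proof of (b).** We use the classical short-time trace expansion ([DS, Chapters 9–12], [Iv]), in the following form. For a fixed small $t$, there are an integer $\sigma_0$ and $\eta_0>0$ such that
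$$\operatorname{Tr}\Theta\big(h^{-1}(-\tfrac12h^2\Delta_g+V)\big)=(2\pi h)^{-d}\operatorname{vol}\{\tfrac12|\xi|^2+V\le0\}+O(h^{2-d}),\tag{18}$$
uniformly over smooth $V$ with $\|V+\frac12\|_{C^{\sigma_0}}\le\eta_0$. Here $0$ is a regular energy, and there are no periods in $(0,2t]$. The term of order $h^{1-d}$ is absent because the subprincipal symbol vanishes. Uniformity holds because the parametrix and stationary phase estimates involve only finitely many derivatives of $V$.

If $\sigma>\sigma_0$ and $k_0$ is large, (18) applies to $V=-F_h/2$. Its main term is
$$(2\pi h)^{-d}|B^d|\int F_h^{d/2}\,d\mathrm{vol}_g=(2\pi)^{-d}|B^d|\operatorname{vol}(g_\omega)\lambda^d+O(h^{1-d+\gamma'}).$$
By (15) and the min–max principle, $\#\{k:\lambda_k(g_\omega)\le\lambda\}$ equals the number of nonpositive eigenvalues of $H-R$. By (16), it differs from $\#\{k:E_k\le0\}$ by at most $\#\{k:|E_k|\le Ch^{1+\gamma'}\}$. This is $O(h^{1-d+\gamma})$, by the first bound in (17) integrated over $X$. The second bound in (17) now gives (b).

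**Proof of (c).** Fix $\sigma_*>\max(\sigma_0,4)$, and consider sequences $\sigma_k\ge\sigma_*$. For an integer $s\ge\sigma_*$, take $\beta=1/(s+1)$ and $1/(3s)<\gamma<\gamma'<\beta/2$.

The argument above applies at a given $n$ whenever $\sigma_k\le s$ at the selected level $k$. Its constants depend on $s$, but not on the sequence or on $k_0$, as long as $k\ge k_0$. So there is $n_s$ with the following property. For such $n\ge n_s$, with probability at least $1-n^{-2}$, both estimates hold on $\lambda^2\in[n,n+1)$ with exponent $1/(3s)$ and constant $1$. Enlarge $n_s$ so that the selected level lies in $[s,n]$.

Choose nondecreasing integers $s(n)\ge\sigma_*$ tending to infinity so slowly that, for large $n$,
$$n\ge n_{s(n)}\qquad\text{and}\qquad\frac1{3s(n)}\ge\sup_{\lambda^2\ge n}\gamma(\lambda).$$
Put $\sigma_k=s(k)$. Then $F$ is smooth, and $F\to1$ in $C^\infty$ as $k_0\to\infty$. For large $n$, the selected level satisfies $k_0\le k\le n$, so $\sigma_k\le s(n)$. Borel–Cantelli completes the proof. ∎

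## References

* [B] P. Bérard, *On the wave equation on a compact Riemannian manifold without conjugate points*, Math. Z. 155 (1977).
* [CG1] Y. Canzani, J. Galkowski, *Eigenfunction concentration via geodesic beams*, J. Reine Angew. Math. 775 (2021).
* [CG2] Y. Canzani, J. Galkowski, *Logarithmic improvements in the Weyl law and exponential bounds on the number of closed geodesics are predominant*, arXiv:2204.11921.
* [CL] A. Chabert, T. Lefeuvre, *Zonal states and improved $L^\infty$ bounds for eigenfunctions of magnetic Laplacians on hyperbolic surfaces*, arXiv:2603.12177.
* [DS] M. Dimassi, J. Sjöstrand, *Spectral Asymptotics in the Semi-Classical Limit*, Cambridge University Press, 1999.
* [H] L. Hörmander, *The spectral function of an elliptic operator*, Acta Math. 121 (1968).
* [IS] H. Iwaniec, P. Sarnak, *$L^\infty$ norms of eigenfunctions of arithmetic surfaces*, Ann. of Math. 141 (1995).
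* [IV] M. Ingremeau, M. Vogel, *Improved $L^\infty$ bounds for eigenfunctions under random perturbations in negative curvature*, arXiv:2403.13739.
* [Iv] V. Ivrii, *Microlocal Analysis and Precise Spectral Asymptotics*, Springer, 1998.
* [M] J. Moy, *Smooth spectral statistics of random perturbations of Schrödinger operators near Anosov energy levels*, arXiv:2610.09869.
* [S] H. Smith, *A parametrix construction for wave equations with $C^{1,1}$ coefficients*, Ann. Inst. Fourier 48 (1998).
* [SZ] C. Sogge, S. Zelditch, *Riemannian manifolds with maximal eigenfunction growth*, Duke Math. J. 114 (2002).
* [W] F. Wegner, *Bounds on the density of states in disordered systems*, Z. Phys. B 44 (1981).
* [Z] M. Zworski, *Semiclassical Analysis*, American Mathematical Society, 2012.
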